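# Slices of non-conformal hyperbolic sets and the Hasselblatt–Schmeling conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** B. Hasselblatt and J. Schmeling conjectured that the dimension of a hyperbolic set is found by adding the dimensions of a stable and an unstable slice. R. Mohammadpour, F. Przytycki and M. Rams confirmed this for thin nonlinear solenoids with transversality and a smooth strong stable foliation.

We prove the conjecture, for Hausdorff and for box dimension, for every basic set of a three-dimensional $C^\infty$ diffeomorphism with a dominated splitting into lines. We assume no thinness, transversality, bunching or genericity, and no regularity of the invariant foliations.

We also show that the unrestricted conjecture is false. It fails in dimension three in every finite smoothness class, and its Hausdorff version fails for an affine horseshoe in $\mathbb R^5$.

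## 1. Introduction. Statement of the results

Let $f$ be a $C^\infty$ diffeomorphism of a three-dimensional manifold. Let $\Lambda$ be a *basic set* of $f$, that is, an infinite, compact, transitive, locally maximal hyperbolic set. Replacing $f$ by $f^{-1}$ if necessary, we assume $\dim E^u=1$. The *slices* through $p\in\Lambda$ are
$$\Lambda^s(p)=\Lambda\cap W^s_{\rm loc}(p),\qquad \Lambda^u(p)=\Lambda\cap W^u_{\rm loc}(p).$$
We write ${\rm HD}$ for Hausdorff dimension, ${\rm BD}$ for box dimension and $P$ for topological pressure on $\Lambda$.

**Definition (Dominated basic set).** The set $\Lambda$ is *dominated* if $E^s=E^c\oplus E^{ss}$ is a sum of continuous invariant line bundles and, in a suitable metric, the functions
$$\eta=\|Df|E^u\|,\qquad \lambda=\|Df|E^c\|,\qquad \nu=\|Df|E^{ss}\|$$
satisfy $\nu<\lambda<1<\eta$.

**Theorem A.** *Let $\Lambda$ be a dominated basic set of a three-dimensional $C^\infty$ diffeomorphism. Then, for every $p\in\Lambda$,*
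$${\rm HD}(\Lambda)={\rm HD}(\Lambda^s(p))+{\rm HD}(\Lambda^u(p)),$$
*and neither summand depends on $p$. The first summand is the supremum, over ergodic measures on $\Lambda$, of the dimensions of their stable conditional measures.*

**Theorem B.** *Under the assumptions of Theorem A, the box dimensions of $\Lambda$ and of all its slices exist, and for every $p\in\Lambda$*
$${\rm BD}(\Lambda)={\rm BD}(\Lambda^s(p))+{\rm BD}(\Lambda^u(p)).$$
*There is $\beta\in[0,1]$ such that the projection of every stable slice along strong stable leaves has Hausdorff and box dimension $\beta$. The number ${\rm BD}(\Lambda^s(p))$ is the root $s$ of*
$$P\big(\beta\log\lambda+(s-\beta)\log\nu\big)=0.$$

The *affinity dimension* $s_0$ is the root of $P(\log\varphi^s)=0$, where $\varphi^s=\lambda^s$ for $s\le1$ and $\varphi^s=\lambda\nu^{s-1}$ for $s\ge1$.

**Definition (Roughness).** A dominated $\Lambda$ is *rough* if it has an unstable slice on no nonempty relatively open part of which $E^u\oplus E^{ss}$ is the restriction of a $C^\infty$ plane field.

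**Theorem C.** *If the set $\Lambda$ in Theorem A is rough, then ${\rm HD}(\Lambda^s(p))={\rm BD}(\Lambda^s(p))=s_0$ for every $p\in\Lambda$.*

Theorem A extends neither to finite smoothness nor to all dimensions.

**Theorem D.** *For every integer $r\ge1$ there is a $C^r$ diffeomorphism of $\mathbb R^3$ with a dominated basic set $\Lambda$ whose unstable slices all have the same dimension, while*
$$\overline{\rm BD}(\Lambda^s(q))<{\rm HD}(\Lambda^s(p))\quad\text{for some }p,q\in\Lambda.$$
*Thus the sum formula fails both for Hausdorff and for upper box dimension.*

**Theorem E.** *There is a $C^\infty$ diffeomorphism of $\mathbb R^5$, locally affine near a basic set $\Lambda$ with a dominated splitting into five lines, such that for all $p,q\in\Lambda$*
$${\rm HD}(\Lambda)>{\rm HD}(\Lambda^s(p))+{\rm HD}(\Lambda^u(q)).$$

**On solenoids and horseshoes.** The sum formula was proved in [HS] for solenoids that are linear in the stable direction. It was extended in [MPR] to thin triangular $C^{1+\varepsilon}$ solenoids satisfying transversality. Dimension formulas for other classes, under transversality, genericity or analyticity assumptions, are in [Bot], [SS], [BS] and [Re]. Theorems A and B need more derivatives than [MPR], but no geometric hypothesis except domination. They allow exact overlaps of the projections, and they allow ${\rm HD}\ne{\rm BD}$.

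**Conformal and planar cases.** For conformal hyperbolic sets the formula is classical [Pe], and for hyperbolic measures it is the theorem of [BPS]. Theorem C is a three-dimensional counterpart of two planar results: that of [BHR] for self-affine sets, and that of Li, Pan, Tong and Xu [LPTX] for dominated non-integrable surface repellers. In the plane one studies a single set. Here it is deformed from one stable leaf to another.

**Motivation.** A stable slice is approximated by a union of thin ellipses, and its dimension depends on how they line up along strong stable leaves. The unstable holonomy is only Hölder and can change this alignment. Nevertheless, Hasselblatt and Schmeling proposed the following.

**Conjecture** ([HS], see also [MPR, §1]). *For Hausdorff dimension and for upper box dimension, $\dim\Lambda=\dim\Lambda^s(p)+\dim\Lambda^u(p)$.*

We show that the spread of the ellipses seen in one slice at one scale can be reproduced in all slices at all small scales. Theorems D and E concern the unrestricted statement; they say nothing against a generic version of it.

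**Outline.** Section 2 fixes notation. Section 3 proves that two unstable leaves whose projections are apart somewhere stay exponentially separated under iteration. It uses the templates of Tsujii and Zhang [TZ] and their higher order versions from [EPZ].

Section 4 converts this separation into dimension by Hochman's inverse theorem [Ho]. Comparing two projections through a sumset is the strategy of [Wu] and [LPTX]. We carry it out with limits of components, as in [HoS].

Theorem B is proved in Section 5, and Theorems A and C in Section 6. The models for those arguments are the carpets of [LG] and [FW]. Section 7 contains the counterexamples. The second one builds on the mechanism of Das and Simmons [DS].

## 2. Projections along the strong stable foliation

Passing to an iterate and to a component, we assume $f|_\Lambda$ is mixing. Logarithms are to base 2. The signs $\lesssim$ and $\asymp$ hide constant factors, and $\theta<1$ is a constant close enough to 1.

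Fix a Markov partition of small diameter [Bow]. Its rectangles are the vertices of a graph whose edges are the allowed transitions. A *word* $w$ is a finite path, a *past* $\omega$ is a left-infinite path, and a *future* $x$ is a right-infinite path. All concatenations are understood to be admissible. The coding map $\pi$ satisfies
$$f^{|w|}\pi(\omega,wx)=\pi(\omega w,x).$$
Let $[w]$ be the set of pasts ending with $w$. Let $\lambda_w,\nu_w,\eta_w$ be the products of $\lambda,\nu,\eta$ along a chosen orbit segment with itinerary $w$. The choice changes them by bounded factors. The numbers $\lambda_w$, $\nu_w/\lambda_w$ and $1/\eta_w$ are $O(\theta^{|w|})$.

The points $\pi(\omega,x)$ with $x$ fixed form a set $\Lambda_x$ in a stable disc $W_x$. Every stable slice is covered by finitely many sets $\Lambda_x$ and contains an iterate of one. So it suffices to study these sets.

We use the following standard facts; see [HPS], [PR] and [Pe].

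**(a)** The stable holonomies inside a rectangle are uniformly Lipschitz, since $\dim E^u=1$. The unstable holonomies are uniformly bi-Hölder. Every unstable slice has Hausdorff and box dimension $d^u>0$, where $P(-d^u\log\eta)=0$.

**(b)** The strong stable foliation of $W_x$ is $C^\infty$ inside $W_x$, with uniform bounds, and depends Hölder continuously on $x$.

**(c)** The unstable curves carry $C^\infty$ affine structures preserved by $f$. The bundle $E^u\oplus E^c$ extends to an invariant plane field which is $C^\infty$ along each of them. The local unstable and strong stable curves, the affine structures and the plane field vary continuously in the $C^\infty$ topology.

Project $W_x$ along strong stable leaves to a smooth transversal, parametrized by an interval and chosen Hölder continuously in $x$. Let $Y_x(\omega)\in\mathbb R$ be the image of $\pi(\omega,x)$. Since $f$ preserves the foliation, there are diffeomorphisms $\phi_{w,x}$ of intervals with
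$$Y_x(\omega w)=\phi_{w,x}(Y_{wx}(\omega)),\qquad |\phi_{w,x}'|\asymp\lambda_w.\tag{2.1}$$

For two pasts ending at the same vertex put
$$d_x(\omega,\omega')={\rm dist}(\pi(\omega,x),\pi(\omega',x)),\qquad D_x(\omega,\omega')=|Y_x(\omega)-Y_x(\omega')|.$$
For a set $X$ of futures put $\rho_X=\sup_{x\in X}D_x$. We write $\rho$ when $X$ consists of all admissible futures.

Joining two points of $W_{wx}$ by a strong stable arc and a transversal arc, and applying $f^{|w|}$, gives
$$D_x\lesssim d_x\lesssim D_x+\nu_w\lesssim\lambda_w\quad\text{on }[w]\times[w].\tag{2.2}$$

If $w\ne w'$ have the same length and the same initial and terminal vertices, then
$$d_x(\omega w,\omega'w')\gtrsim\nu_w.\tag{2.3}$$
Indeed, otherwise the two backward orbits stay close for $|w|$ steps. Take a point which has only one coding, with $w$ occurring in it, and replace $w$ by $w'$. By expansiveness this gives a second coding of the same point.

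**Lemma 2.1.** *For a word $u$ and futures $x,x'$ following it, there is a number $a=a(u,x,x')$, with $|a|\asymp1$, having the following property. For every word $w$ ending with $u$, the oscillation of $aY_{x'}-Y_x$ on $[w]$ is $O(\theta^{|u|}\lambda_w)$.*

*Proof.* The derivative $\phi'_{w,x}(y)$ is a product of one-step derivatives. By (b), the factor $j$ steps from the end is multiplied by $1+O(\theta^j)$ when $x$ is replaced by $x'$. For $j\le|u|$, it is determined by $u$ and $x$ up to a factor $1+O(\theta^{|u|-j})$. Splitting the product at $j=|u|/2$ gives
$$\phi'_{w,x}/\phi'_{w,x'}=a\big(1+O(\theta^{|u|/2})\big).$$
Also $|Y_{wx}-Y_{wx'}|\lesssim\theta^{|w|}$. Apply (2.1) and enlarge $\theta$. ∎

## 3. Smoothness vs separation

An *$l$-net* is a set of futures starting at one vertex such that every word of length $l$ starting there is a prefix of one of them.

**Proposition 3.1.** *For every $A$ there are $l,B,m_0$ with the following property. Suppose $\omega,\omega'$ have a common suffix of length $m\ge m_0$ and $\rho(\omega,\omega')\ge2^{-Am}$. Then*
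$$\rho_X(\omega v,\omega'v)\ge2^{-B(m+|v|)}$$
*for every word $v$ and every $l$-net $X$. If $\Lambda$ is rough, it suffices to assume $\sup_xd_x(\omega,\omega')\ge2^{-Am}$.*

**Definition 3.2.** A *flat sequence* consists of pairs $\omega_i,\omega_i'$ with a common suffix of length $n_i\to\infty$, and $i$-nets $X_i$, such that for some constant $A'$
$$\inf_xd_x(\omega_i,\omega_i')\ge2^{-A'n_i},\qquad\rho_{X_i}(\omega_i,\omega_i')\le2^{-in_i}.$$

We shall show that a flat sequence forces smoothness, and that smoothness gives the proposition.

Let $C_\omega$ be the smallest local unstable arc containing all the points $\pi(\omega,x)$. Parametrize it affinely by $[0,1]$, and let $t_\omega(x)$ be the parameter of $\pi(\omega,x)$. These parameters form a perfect set $K_\omega$. We have
$$t_\omega(ux)=\psi_{\omega,u}(t_{\omega u}(x)),$$
where $\psi_{\omega,u}:[0,1]\to[0,1]$ is affine and $|\psi'_{\omega,u}|\asymp1/\eta_u$. By compactness, for each $r$ there is $l$ such that
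$$t_\omega(X)\text{ contains }r+1\text{ uniformly separated points, for all }\omega\text{ and all }l\text{-nets }X.\tag{3.1}$$

By (c) there are $C^\infty$ charts $(t,y,z)$ around the arcs $C_\omega$, depending continuously on $\omega$ in the $C^\infty$ topology, with two properties. The $t$-axis is the affinely parametrized unstable curve, and $\ker dz=E^u\oplus E^c$ along it.

Call such a family of charts *$k$-adapted* if, for all $\omega$ and $x$, the strong stable leaf through $\pi(\omega,x)$ satisfies
$$y=T_\omega(x)z^k+O(|z|^{k+1})\tag{3.2}$$
for some number $T_\omega(x)$. Then $T$ is continuous and the error is uniform. Every family is 1-adapted. When needed, smooth functions on $[0,1]$ are extended to $\mathbb R$ by a fixed continuous linear extension operator.

**Lemma 3.3.** *If a flat sequence exists, then $k$-adapted charts exist for every $k$.*

*Proof.* Suppose the charts are $k$-adapted. It suffices to show that $T_\omega=\widehat T_\omega\circ t_\omega$, where $\widehat T_\omega\in C^\infty[0,1]$ depends continuously on $\omega$. Replacing $y$ by $y-\widehat T_\omega(t)z^k$ then gives $(k+1)$-adapted charts.

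Step 1. *The equation for $T$.* Let $a$ be an edge. From the chart of $\omega$ to that of $\omega a$, the last two components of $f$ have the form
$$yU(t,y,z)+V(t,z),\qquad b(t)z+O(y^2+z^2),$$
where $U(t,0,0)$ and $b(t)$ do not vanish. Let $V_j(t)$ be the Taylor coefficients of $V$ in $z$.

On the strong stable leaf of $\pi(\omega,ax)$ we have $t=t_\omega(ax)+O(z)$, and $V=O(z^k)$ by invariance. A smooth function vanishing on a perfect set vanishes there to infinite order. So, by induction on $j$, the functions $V_j$ with $j<k$ vanish to infinite order at all the points $t_\omega(ax)$. Comparing the coefficients of $z^k$ now gives
$$T_{\omega a}(x)=\alpha_{\omega a}(t)T_\omega(ax)+\kappa_{\omega a}(t),\qquad t=t_{\omega a}(x).$$
Here $\alpha_{\omega a}$ and $\kappa_{\omega a}$ are $U(\cdot,0,0)/b^k$ and $V_k/b^k$ composed with $\psi_{\omega,a}$. They are smooth, and $\alpha_{\omega a}$ has no zeros.

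Let $\omega^j$ be $\omega$ with its last $j$ edges removed, and let $\psi_j$ be the corresponding affine map. The product
$$e_\omega(t)=\prod_{j\ge0}\frac{\alpha_{\omega^j}(\psi_j(t))}{\alpha_{\omega^j}(\psi_j(0))}$$
converges in $C^\infty$. After replacing $y$ by $y/e_\omega(t)$, every $\alpha_\omega$ is constant in $t$.

Let $\alpha_{\omega,u}$ be the product of these constants along $u$. Choose $r_0$ with $|\alpha_{\omega,u}|\,|\psi'_{\omega,u}|^{r_0}\lesssim\theta^{|u|}$. Define $S_\omega\in C^\infty[0,1]$, with zero $(r_0-1)$-jet at $0$, by
$$S_\omega^{(r_0)}=\sum_{j\ge0}\alpha_{\omega^0}\cdots\alpha_{\omega^{j-1}}\,(\kappa_{\omega^j}\circ\psi_j)^{(r_0)}.$$
Then $\widetilde T_\omega=T_\omega-S_\omega\circ t_\omega$ satisfies
$$\widetilde T_{\omega u}(x)=\alpha_{\omega,u}\widetilde T_\omega(ux)+Q_{\omega,u}(t_{\omega u}(x)),\tag{3.3}$$
where $Q_{\omega,u}$ is a polynomial of degree less than $r_0$. Its coefficients, and $\alpha_{\omega,u}$, are $O(C^{|u|})$.

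Step 2. *$\widetilde T$ is rational for one past.* Take a member of the flat sequence and omit the index $i$. Let $m=\lfloor\tau n\rfloor$, for a small fixed $\tau>0$, and put $\epsilon_n=\theta^{n/2}$. Write $\omega=\bar\omega u$ and $\omega'=\bar\omega'u$ with $|u|=m$, and put $\psi=\psi_{\bar\omega,u}$. In the chart of $\bar\omega$, the unstable curve of $\bar\omega'$ is a graph $(y,z)=(g_1(t),g_2(t))$ with uniform bounds on all derivatives.

For $x\in X$ let $p=\pi(\bar\omega,ux)$ and $q=\pi(\bar\omega',ux)$. Then $2^{-A'n}\lesssim{\rm dist}(p,q)\lesssim\epsilon_n$. By (2.1), $q$ is within $O(C^m2^{-in})$ of the strong stable leaf of $p$. Let $t'$ be the first coordinate of $q$. For large $i$, (3.2) gives
$$|g_2(t')|\gtrsim2^{-A'n},\qquad\widetilde T_{\bar\omega}(ux)=\frac{g_1(t')}{g_2(t')^k}-S_{\bar\omega}(t')+O(\epsilon_n).$$
Moreover $t'=\psi(s')$, where $s'=t_\omega(x)+O(C^m\epsilon_n)$.

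Replace $g_1$, $g_2$ and $S_{\bar\omega}$ by their Taylor polynomials of degree $r$ at $\psi(0)$. This changes their values at $t'$ by $O(\theta^{mr})$. So the last formula remains true for some $r$ depending only on $k,A',\tau$. By (3.3) we obtain rational functions $R_i$ of bounded degree such that
$$\widetilde T_{\omega_i}(x)=R_i(s')+O(C^{2m}\epsilon_n),\qquad x\in X_i.$$
We take $\tau$ so small that $C^{2m}\epsilon_n\to0$.

Write $R_i=F_i/G_i$, with the joint coefficient vector of the polynomials $F_i,G_i$ of norm one. Along a subsequence, $\omega_i\to\omega$ and $(F_i,G_i)\to(F,G)\ne(0,0)$. The nets become dense, so
$$G(t_\omega(x))\,\widetilde T_\omega(x)=F(t_\omega(x))\quad\text{for all }x.$$
Since $K_\omega$ is infinite, $G\ne0$.

Step 3. *$\widetilde T$ is polynomial for all pasts.* Choose $u$ such that $G$ has no zero in $\psi_{\omega,u}[0,1]$, and put $\omega_0=\omega u$. By (3.3), $\widetilde T_{\omega_0}$ is a smooth function of $t_{\omega_0}$. By Taylor's formula, (3.3) and the choice of $r_0$, the function $\widetilde T_{\omega_0v}$ is within $O(\theta^{|v|})$ of a polynomial in $t_{\omega_0v}$ of degree less than $r_0$. These polynomials have bounded coefficients, by (3.1).

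Every past is a limit of pasts $\omega_0v$ with $|v|\to\infty$. Hence every $\widetilde T_\omega$ is a polynomial in $t_\omega$ of degree less than $r_0$. By Lagrange interpolation it depends continuously on $\omega$. Adding $S_\omega$ gives $\widehat T_\omega$. ∎

*Proof of Proposition 3.1.* Suppose first that there is no flat sequence. Then the assertion holds under the weaker assumption on $d_x$. Indeed, by (a), counterexamples with $l=B=m_0=i$ would give a flat sequence of pairs $(\omega v,\omega'v)$, with $n=m+|v|$. This case includes all rough $\Lambda$, because in 2-adapted charts $E^u\oplus E^{ss}=\ker dy$ on $K_\omega$.

In the remaining case we have $k$-adapted charts for all $k$. Write $\omega=\omega_0u$ and $\omega'=\omega_0'u$ with $|u|=m$. Extend $uv$ to a future, and let $u_n$ be its prefix of length $n$. Put $\ell_n=1/\eta_{u_n}$ and
$$M_n(X)=\sup_{x\in X}D_{u_nx}(\omega_0,\omega_0')\asymp\lambda_{u_n}^{-1}\rho_X(\omega_0u_n,\omega_0'u_n).$$
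Write $M_n$ when $X$ consists of all futures. Fix integers $r=r(A)$ and $L$ such that, for large $m$, we have $M_m\ge\ell_m^{r+1/2}$ and $\ell_{Ln}\le\ell_n^2$ for all $n\ge m$. Take $l$ from (3.1).

*Claim.* If $n$ is large and $M_n\ge\ell_n^{r+1/2}$, then $M_{n'}(X)\ge\ell_{n'}^r\ell_n^{0.7}$ for all $n\le n'\le Ln$ and all $l$-nets $X$.

For $n'=Ln$ the conclusion implies the hypothesis at $Ln$. So by induction $M_{n'}(X)\gtrsim\ell_{n'}^{r+1}$ for all $n'\ge m$, which proves the proposition.

To prove the claim let $j=\lfloor\tau n\rfloor$. Choose $\tau$ small and then $k$ large, both depending only on $r$, so that for large $n$
$$\lambda_{u_j}\ge\ell_n^{0.1},\qquad\ell_j^{r+1}\ge\ell_n^{0.1},\qquad\theta^{jk}\le\ell_{Ln}^{r+1}.$$
In the $k$-adapted chart of $\omega_0u_j$, the curve $C_{\omega_0'u_j}$ is a graph on which $|z|\lesssim\theta^j$. Let $y=g(t)$ on this graph, and let $t'(x)$ be the first coordinate of $\pi(\omega_0'u_j,x)$. The quantity $D_x(\omega_0u_j,\omega_0'u_j)$ is comparable to the distance from this point to the leaf (3.2). Hence it is comparable to $|g(t'(x))|$, up to an additive error $O(\theta^{jk})$.

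Let $I_n$ be the interval of first coordinates of the arc $f^{j-n}(C_{\omega_0'u_n})$. Then $I_{n'}\subset I_n$ and $|I_n|\asymp\ell_n/\ell_j$. The hypothesis gives
$$\sup_{I_n}|g|\gtrsim\ell_n^{r+0.6}.$$
Let $Q$ be the Taylor polynomial of $g$ of degree $r$ at a point of $I_{n'}$. Then
$$|g-Q|\lesssim\ell_n^{r+0.9}\ \text{ on }I_n,\qquad|g-Q|\lesssim\ell_{n'}^r\ell_n^{0.9}\ \text{ on }I_{n'}.$$
In particular $\sup_{I_n}|Q|\gtrsim\ell_n^{r+0.6}$.

By (3.1), the net provides $r+1$ points of $I_{n'}$ at mutual distances $\gtrsim|I_{n'}|$. By Lagrange interpolation, at one of them
$$|Q|\gtrsim(\ell_{n'}/\ell_n)^r\sup_{I_n}|Q|\gtrsim\ell_{n'}^r\ell_n^{0.6}.$$
The same lower bound follows for $|g|$ there, and hence for $M_{n'}(X)$. The constants depend only on $r$, so the claim holds for large $n$. ∎

## 4. Entropy of projections

**Definition 4.1.** A *Bernoulli system* is a finite set of words of a common length, called *blocks*, with a positive probability vector $p$. All blocks begin and end at a fixed vertex $o$.

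Let $\mathbb P$ be the law of a past made of independent blocks, and let $h=H(p)$. Let $\chi_1<\chi_2$ be the almost sure limits of $-\frac1n\log\lambda_w$ and $-\frac1n\log\nu_w$, where $w$ consists of the last $n$ blocks. Until Definition 4.5, futures start at $o$ and constants may depend on the system.

For a random variable or vector $Z$, put $[Z]_n=\lfloor2^nZ\rfloor$ and $H_n(Z)=H([Z]_n)$. We use the same notation for its law. Let $\mu_x$ be the law of $Y_x$ under $\mathbb P$, and put
$$b_n=\inf_xH_n(Y_x).$$

Let $w(i)$ be the shortest suffix, made of blocks, with $\lambda_{w(i)}\le2^{-i}$. Given $w(i)=w$, the variable $Y_x$ has law $\mu_{x,w}=(\phi_{w,x})_*\mu_{wx}$. So by (2.1),
$$H([Y_x]_i\mid w(i))\le C,\qquad H([Y_x]_{i+j}\mid w(i))\ge b_j-C.\tag{4.1}$$
Thus $b_{i+j}\ge b_i+b_j-2C$, and we can define
$$\gamma=\lim_{n\to\infty}\frac{b_n}n\in[0,1],\qquad\delta(\mathbb P)=\frac{h+\gamma(\chi_2-\chi_1)}{\chi_2}.$$

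**Lemma 4.2.** *For every $\varepsilon>0$ there is $q>1$ such that, uniformly in $x$,*
$$\Sigma_n(x):=\sum_I\mu_x(I)^q\lesssim2^{-(q-1)(\gamma-\varepsilon)n},$$
*where $I$ runs over the dyadic intervals of length $2^{-n}$.*

*Proof.* We use the submultiplicativity argument of [PS]. For $I$ of length $2^{-i-j}$, Hölder's inequality gives
$$\mu_x(I)^q\le\Big(\sum_{w:\,\mu_{x,w}(I)>0}\mathbb P[w]\Big)^{q-1}\sum_w\mathbb P[w]\,\mu_{x,w}(I)^q,$$
where $w$ runs over the values of $w(i)$. Each $\mu_{x,w}$ lives on an interval of length $O(2^{-i})$, and $\sum_I\mu_{x,w}(I)^q\le C^{q-1}\Sigma_j(wx)$. Summing over $I$,
$$\Sigma_{i+j}(x)\le C^{q-1}\sup_z\Sigma_j(z)\int\mu_x\big(B(y,C2^{-i})\big)^{q-1}d\mu_x(y)\le C_1^{q-1}\,\Sigma_i(x)\sup_z\Sigma_j(z).$$
The last step is again Hölder's inequality, and $C_1$ does not depend on $q$.

Fix $j$ with $b_j>(\gamma-\varepsilon)j+\log C_1$. As $q\to1$, the quantity $-\log\Sigma_j(z)/(q-1)$ tends to $H_j(Y_z)$. The convergence is uniform in $z$, since the number of intervals involved is bounded. Take $q$ close to 1 and iterate. ∎

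**Lemma 4.3.** *For every $x$, the measure $\mu_x$ has lower local dimension at least $\gamma$ almost everywhere. The image of $\mathbb P$ in $\Lambda_x$ has lower local dimension at least $\delta(\mathbb P)$ almost everywhere.*

*Proof.* By Lemma 4.2 and Markov's inequality, uniformly in $z$,
$$\mu_z\big\{y:\mu_z(B(y,2^{-j}))>2^{-(\gamma-2\varepsilon)j}\big\}\lesssim2^{-(q-1)\varepsilon j}.$$
The Borel–Cantelli lemma gives the first assertion.

For the second, write $\omega=\bar\omega w$, where $w$ consists of the last $n$ blocks. By (2.3), the ball of radius $c\nu_w$ about $\pi(\omega,x)$ contains only pasts of the system of the form $\bar\omega'w$. For these, $D_{wx}(\bar\omega,\bar\omega')\lesssim\nu_w/\lambda_w$.

Apply the displayed estimate conditionally on $w$, with $z=wx$ and $j=\lfloor n(\chi_2-\chi_1-\varepsilon)\rfloor$. Almost surely, for large $n$, the ball has measure at most $\mathbb P[w]\,2^{-(\gamma-2\varepsilon)j}$. Finally $\mathbb P[w]=2^{-nh+o(n)}$ and $\nu_w=2^{-n\chi_2+o(n)}$. ∎

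A *level $k$ component* of a measure on $[0,1]$ is its restriction to a dyadic interval of length $2^{-k}$, normalized and rescaled to $[0,1]$. The interval is chosen at random according to its mass.

**Inverse theorem** ([Ho, Theorem 2.7]). *For $\varepsilon>0$ and $m\in\mathbb N$ there is $\varepsilon'>0$ such that the following holds for large $j$. Let $\mu,\mu'$ be probability measures on $[0,1]$ with $H_j(\mu*\mu')<H_j(\mu)+\varepsilon'j$. Then more than $(1-\varepsilon)j$ of the levels $1\le k\le j$ have one of two properties:*

- *with probability greater than $1-\varepsilon$, the level $k$ component of $\mu$ has $H_m>(1-\varepsilon)m$;*
- *with probability greater than $1-\varepsilon$, the level $k$ component of $\mu'$ has $H_m<\varepsilon m$.*

**Proposition 4.4.** *Let $\gamma<1$. Let $x,x'$ be futures, depending on $n$, such that $H_n(Y_x)$ and $H_n(Y_{x'})$ are at most $\gamma n+o(n)$. Then $H_n(Y_x,Y_{x'})\le\gamma n+o(n)$.*

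*Proof.* Step 1. *Coordinates.* Put $J=\lfloor\sqrt n\rfloor$, and let $u$ consist of the last $CJ$ blocks, with $C$ a large integer. With the random number $a=a(u,x,x')$ of Lemma 2.1, put
$$Y=Y_x,\qquad Z=aY_{x'}-Y_x.$$
Since $H(u)=o(n)$ and $|a|\asymp1$, we have $H_n(Y+Z)\le\gamma n+o(n)$, and it suffices to bound $H_n(Y,Z)$. There is $i_0=O(J)$ such that, for $i\ge i_0$, the oscillation of $Z$ on $[w(i)]$ is $O(2^{-i-J})$.

Let $\mathbb E_i$ denote the average over $0\le i<n$. By telescoping, for $j\le J$,
$$\mathbb E_iH([Y]_{i+j}\mid[Y]_i)\le\frac jnH_{n+j}(Y)\le(\gamma+o(1))j.\tag{4.2}$$
The same holds for $Y+Z$.

Step 2. *Independence at most scales.* Consider the conditional mutual information
$$I_{i,j}=I\big([Y]_{i+j};[Z]_{i+j}\mid[Y]_i,[Z]_i\big).$$
For $i\ge i_0$, the word $w(i)$ determines $[Y]_i$ and $[Z]_{i+J}$ up to boundedly many values. So (4.1) gives
$$H([Y]_{i+J}\mid[Y]_i,[Z]_{i+J})\ge b_J-C.$$
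With (4.2), this yields $\mathbb E_iI_{i,J}=o(J)$.

The chain rule gives $I_{i,j+j'}\ge I_{i,j}+I_{i+j,j'}$. Cutting $J$ into pieces of a fixed length $m$, we obtain
$$\mathbb E_iI_{i,m}\to0\quad\text{for every }m.\tag{4.3}$$

Step 3. *Passing to the limit.* Choose $i<n$ uniformly, condition on a random value of $([Y]_i,[Z]_i)$, and take the law of the binary digits of $Y$ and $Z$ after place $i$. This is a random probability measure on $\{0,1\}^{\mathbb N}\times\{0,1\}^{\mathbb N}$. Take a subsequence realizing $\limsup H_n(Y,Z)/n$ along which its distribution converges, to $\mathcal Q$ say. Entropies of finitely many digits are continuous functions of such a measure.

The distribution $\mathcal Q$ is invariant under passing to a random component, because we averaged over $i$. By (4.3) it is carried by product measures $\mu\times\mu'$. Let $U_j,U_j'$ be the integers formed by the first $j$ digits of the two coordinates. By the chain rule and (4.2),
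$$\lim\frac{H_n(Y,Z)}n=\mathbb E_{\mathcal Q}\big(H_1(\mu)+H_1(\mu')\big),$$
$$\mathbb E_{\mathcal Q}H_j(\mu)\le\gamma j,\qquad\mathbb E_{\mathcal Q}H(U_j+U_j')\le\gamma j+2.\tag{4.4}$$
It remains to prove $\mathbb E_{\mathcal Q}H_1(\mu')=0$.

We first bound $H_j(\mu)$ from below. Condition on $w(i)=w$ and on a value of $([Y]_i,[Z]_i)$ whose probability given $w$ is $\varpi$. The resulting law of $Y$ is at most $\mu_{x,w}/\varpi$. Shannon entropy is at least Rényi entropy of order $q$. So by Lemma 4.2 this law has
$$H_{i+j}\ge(\gamma-\varepsilon)j-C_\varepsilon\big(1+\log(1/\varpi)\big).$$
For $i\ge i_0$ the mean of $\log(1/\varpi)$ is bounded. By concavity of entropy, and in the limit,
$$\mathbb E_{\mathcal Q}\big((\gamma-\varepsilon)j-H_j(\mu)\big)_+\le C_\varepsilon'.$$
Together with (4.4), this shows that
$$H_j(\mu)/j\to\gamma\quad\text{in }L^1(\mathcal Q).\tag{4.5}$$

Step 4. *The inverse theorem.* Fix $\varepsilon<1-\gamma$ and $m$. The difference $H(U_j+U_j')-H_j(\mu)$ is nonnegative, and its mean is $o(j)$ by (4.4) and (4.5). So, with $\mathcal Q$-probability tending to one as $j\to\infty$, the inverse theorem applies to $\mu$ and $\mu'$ truncated after $j+m$ digits. By the invariance of $\mathcal Q$,
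$$\mathcal Q\big\{H_m(\mu)>(1-\varepsilon)m\ \text{ or }\ H_m(\mu')<\varepsilon m\big\}\ge(1-\varepsilon)^2.$$
As $m\to\infty$, the first event has probability tending to zero, by (4.5). Hence $\limsup_m\mathbb E_{\mathcal Q}H_m(\mu')/m\le3\varepsilon$. But invariance and the product structure give $\mathbb E_{\mathcal Q}H_m(\mu')=m\,\mathbb E_{\mathcal Q}H_1(\mu')$. Let $\varepsilon\to0$. ∎

We can now pass from one scale to all scales.

**Definition 4.5.** A set $\mathcal U$ of words of length $N$ is *$\varepsilon$-homogeneous* if its words share their initial vertex and their last $\lceil\varepsilon N\rceil$ edges, and satisfy $\lambda_w\in[\lambda_*,2\lambda_*]$ and $\nu_w\in[\nu_*,2\nu_*]$ for some $\lambda_*,\nu_*$. Two words $w,w'\in\mathcal U$ are *close* if $\rho(\omega,\omega')<\lambda_*$ for some $\omega\in[w]$, $\omega'\in[w']$.

For large $N$, the words of length $N$ split into $2^{O(\varepsilon N)}$ homogeneous sets. By (2.2), the cylinders of pairwise close words have a union of $\rho$-diameter $O(\lambda_*)$.

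**Proposition 4.6.** *Let $\varepsilon>0$, $a\in[0,1]$, and let $N$ be large in terms of $\varepsilon$. Let $p$ be a positive probability vector on an $\varepsilon$-homogeneous set $\mathcal U$. Suppose that $p(S)\le\lambda_*^a$ for every set $S$ of pairwise close words. Then there is a Bernoulli system with*
$$\gamma\ge a-O(1/N),\qquad h\ge H(p)-O(1),$$
$$\chi_1=\log(1/\lambda_*)+O(1),\qquad\chi_2=\log(1/\nu_*)+O(1).$$
*If $\Lambda$ is rough, it suffices to assume the bound for singletons $S$.*

*Proof.* Apply Proposition 3.1 with $m=\lceil\varepsilon N\rceil$ and $A=C/\varepsilon$, where $C$ is so large that $2^{-Am}\le\nu_*^2$. This gives $l$ and $B$, independent of $N$.

Using fixed connecting words $c,c'$, turn each $w\in\mathcal U$ into a block $cwc'$ of length $N'=N+O(1)$. Add further blocks of this length, of total probability at most $N^{-2}$, so that every word of length $l$ starting at $o$ is a prefix of a block. Rescale $p$ accordingly. The assertions on $h,\chi_1,\chi_2$ are clear. To bound $\gamma$ we may assume $\gamma<1$.

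For each $n$ choose $x$ with $H_n(Y_x)\le b_n+1$. Let $X$ be the set of futures $wx$, where $w$ is a block. It is an $l$-net. By concavity, $H_n(Y_x)$ is at least a fixed weighted mean of the numbers $H_n(Y_{wx})$, minus a constant. Each of these numbers is at least $b_n$, so each exceeds $b_n$ by a bounded amount. Proposition 4.4 now shows that $V=([Y_z]_n)_{z\in X}$ satisfies
$$H(V)\le\gamma n+o(n).$$

Let $w_1,w_2,\dots$ be the blocks of the past, counted from the end. Let $j=\lfloor\tau n\rfloor$, with $\tau>0$ so small that $BN'j<n$ and always $\lambda_{w_j\cdots w_1}\ge2^{-n/2}$.

Fix $i\le j$ and the values of $V,w_1,\dots,w_{i-1}$. Let $S\subset\mathcal U$ be the set of words $w$ for which $w_i=cwc'$ is still possible. By Proposition 3.1 these words are pairwise close. In the rough case there is at most one of them, by (2.3).

So the event that $w_i$ comes from $S$ has prior probability at most $\lambda_*^a$, while its posterior probability has mean at least $1-N^{-2}$. Mutual information is the mean relative entropy of the posterior with respect to the prior. Therefore
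$$I(w_i;V\mid w_1,\dots,w_{i-1})\ge(1-N^{-2})\,a\log(1/\lambda_*)-1=:H_*.$$
On the other hand, (2.1) gives $H(V\mid w_1,\dots,w_j)\ge\gamma(n-j\chi_1)-o(n)$. Adding these bounds,
$$\gamma n+o(n)\ge jH_*+\gamma(n-j\chi_1).$$
Hence $\gamma\chi_1\ge H_*$. ∎

## 5. Box dimension

Let $\mathcal N(E,r)$ be the least number of balls of radius $r$ covering $E$. Let $\mathcal S_r$ be the set of words that occur as the shortest suffix $w$ of some past with $\nu_w\le r$. For these words $\nu_w\asymp r$.

*Proof of Theorem B.* Step 1. *Projections.* Let $\beta$ be the supremum of $\gamma$ over all Bernoulli systems, and let $\widehat\Lambda_x$ be the range of $Y_x$. Any future can be preceded by a short word starting at $o$. So Lemma 4.3 gives ${\rm HD}(\widehat\Lambda_x)\ge\beta$ for every $x$. We claim that
$$\mathcal N(\widehat\Lambda_x,r)=r^{-\beta+o(1)}\quad\text{uniformly in }x.\tag{5.1}$$
The lower bound follows from the definition of $b_n$.

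Suppose that $\mathcal N(\widehat\Lambda_x,r)\ge r^{-a}$ for arbitrarily small $r$ and some $x=x(r)$. Choose $\gtrsim r^{-a}$ pasts whose projections are $Cr$-separated, with $C$ large. For each take the shortest suffix $w$ with $\lambda_w\le r$. These words are distinct, and at least $r^{-a+O(\varepsilon)}$ of them form an $\varepsilon$-homogeneous set. No two words of that set are close. Proposition 4.6, with uniform $p$, gives $\beta\ge a-O(\varepsilon)$. This proves (5.1).

Step 2. *Slices.* For $w\in\mathcal S_r$, (2.1) and (2.2) give
$$\mathcal N(\pi([w],x),r)\asymp\mathcal N(\widehat\Lambda_{wx},\nu_w/\lambda_w).$$
By (2.3), the pieces $\pi([w],x)$ fall into $O(\log(1/r))$ families, each of them $cr$-separated. Hence, summing over the words that can precede $x$,
$$\mathcal N(\Lambda_x,r)=r^{o(1)}\sum_{w\in\mathcal S_r}(\lambda_w/\nu_w)^\beta.$$
Let $s$ be the root in Theorem B. The Gibbs property for the corresponding potential gives $\sum_{w}\lambda_w^\beta\nu_w^{s-\beta}\asymp1$. Thus $\mathcal N(\Lambda_x,r)=r^{-s+o(1)}$, uniformly in $x$.

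Step 3. *The whole set.* Take a maximal $r$-separated subset of one unstable slice of a rectangle. It has $r^{-d^u+o(1)}$ points. By (a), the stable slices through them are $cr$-separated, and their union is $Cr$-dense in the rectangle. So $\mathcal N(\Lambda,r)=r^{-d^u-s+o(1)}$. ∎

## 6. Hausdorff dimension

Let $\delta_*$ be the supremum of $\delta(\mathbb P)$ over all Bernoulli systems.

*Proof of Theorem A.* Step 1. *Lower bounds.* Lemma 4.3 gives ${\rm HD}(\Lambda_x)\ge\delta_*$ for all $x$. The sets $\Lambda_x$ are the fibres of a Lipschitz map from a rectangle onto an unstable slice. By Eilenberg's inequality [Fe, 2.10.25], the dimension of the domain of a Lipschitz map is at least that of its image plus the infimum of the dimensions of its fibres. So ${\rm HD}(\Lambda)\ge d^u+\delta_*$.

Step 2. *A measure on the pasts.* Let $s>0$ be smaller than ${\rm HD}(\Lambda_x)$ for some $x$, or smaller than ${\rm HD}(\Lambda)-d^u$. We must show that $s\le\delta_*$.

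Take a Frostman measure on $\Lambda_x$ with exponent $s$, or on a rectangle with exponent greater than $s+d^u$. Lift it to the symbolic space, and let $\sigma$ be its projection to the pasts. For every word $w$,
$$\sigma(U)\lesssim\nu_w^s\quad\text{if }U\subset[w],\ {\rm diam}_\rho U\lesssim\nu_w;\qquad\sigma[w]\lesssim\lambda_w\nu_w^{s-1}.\tag{6.1}$$
Indeed, by (2.2), in every slice $U$ is covered by $O(1)$ balls of radius $\nu_w$, and $[w]$ by $O(\lambda_w/\nu_w)$ such balls. For a rectangle, use $\nu_w^{-d^u+o(1)}$ slices as in Section 5, Step 3.

For long words define $g(w)$ by
$$\sigma[w]=\nu_w^s(\lambda_w/\nu_w)^{g(w)}.$$
By (6.1), $g(w)\le1+O(1/|w|)$. Let $\omega|n$ be the suffix of $\omega$ of length $n$, and fix $\varepsilon>0$. Considering the function $\max\{0,\liminf_ng(\omega|n)\}$, we find $g_0\in[0,1]$, $n_0$ and a set $E$ with $\sigma(E)>0$ such that, for every $\omega\in E$:

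1. $g(\omega|n)\le g_0+\varepsilon$ for infinitely many $n$;
2. if $g_0>2\varepsilon$, then $g(\omega|n)\ge g_0-\varepsilon$ for all $n\ge n_0$.

Step 3. *Non-concentration.* Suppose $g_0>2\varepsilon$. Let $E_r$ be the union of the cylinders $[w]$, $w\in\mathcal S_r$, that meet $E$. These sets increase with $r$. We claim that
$$M(r):=\sup\{\sigma(E_r\cap U):{\rm diam}_\rho U\le r\}\le Kr^{g_0-2\varepsilon}\tag{6.2}$$
for some $K$.

Let $r$ be small, ${\rm diam}_\rho U\le r$, and let $[w]$ be one of the cylinders forming $E_r$. By (6.1) and property 2,
$$\sigma([w]\cap U)\lesssim\sigma[w]\,(r/\lambda_w)^{g_0-\varepsilon}.$$
Group the cylinders meeting $U$ according to the power $b$ of 2 with $\lambda_w\in[b,2b)$. By domination, $b\ge r^{1-c}$ for some $c>0$. The union of a group has $\rho$-diameter at most $Cb$ and lies in $E_{Cb}$. Hence
$$M(r)\lesssim\sum_{b\ge r^{1-c}}(r/b)^{g_0-\varepsilon}M(Cb).$$
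If (6.2) holds at all scales at least $2r$, the right side is $O(Kr^{g_0-2\varepsilon}r^{c\varepsilon})$. So (6.2) holds at $r$, provided $r$ is below a threshold independent of $K$. Choose $K$ to cover the scales above that threshold, and use induction.

Step 4. *The conclusion.* Put $F_N=\{\omega\in E:g(\omega|N)\le g_0+\varepsilon\}$. By property 1 and the Borel–Cantelli lemma, $\sigma(F_N)\ge N^{-2}$ for infinitely many $N$. For such a large $N$, the words $\omega|N$ with $\omega\in F_N$ contain an $\varepsilon$-homogeneous set $\mathcal U$ of total mass at least $2^{-O(\varepsilon N)}$. Discard the words of mass zero, and let $p_w$ be proportional to $\sigma[w]$. Then
$$H(p)\ge s\log(1/\nu_*)-g_0\log(\lambda_*/\nu_*)-O(\varepsilon N).$$

The cylinders of $\mathcal U$ lie in $E_{C\lambda_*}$. So by (6.2), the hypothesis of Proposition 4.6 holds with some $a\ge g_0-O(\varepsilon)$. If $g_0\le2\varepsilon$, take $a=0$. The resulting Bernoulli system satisfies
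$$h+\gamma(\chi_2-\chi_1)\ge s\chi_2-O(\varepsilon N).$$
Thus $\delta_*\ge s-O(\varepsilon)$, with a constant independent of $\varepsilon$. We conclude that ${\rm HD}(\Lambda_x)=\delta_*$ for all $x$, and ${\rm HD}(\Lambda)=d^u+\delta_*$.

Finally, $\pi$ is injective on two-sided sequences of blocks, by the argument for (2.3). The two-sided Bernoulli measure, averaged over the length of a block, is therefore an ergodic measure whose stable conditional measures have dimension at least $\delta(\mathbb P)$, by Lemma 4.3. No stable conditional measure has dimension exceeding that of the slices. This proves the last assertion. ∎

*Proof of Theorem C.* Let $\varphi^{s_0}_w$ be the product of $\varphi^{s_0}$ along $w$. The Gibbs property gives $\sum_{|w|=N}\varphi^{s_0}_w\asymp1$. Choose an $\varepsilon$-homogeneous set carrying at least $2^{-O(\varepsilon N)}$ of this sum, and let $p_w$ be proportional to $\varphi^{s_0}_w$ on it. Then $p_w\le2^{O(\varepsilon N)}\varphi_w^{s_0}$.

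The rough case of Proposition 4.6 applies with $a=\min\{1,s_0\}-O(\varepsilon)$. Substituting in the definition of $\delta(\mathbb P)$ gives $\delta_*\ge s_0-O(\varepsilon)$.

Conversely ${\rm BD}(\Lambda_x)\le s_0$. For $s_0\ge1$ this follows from Theorem B and $\beta\le1$. For $s_0\le1$, cover $\Lambda_x$ by $O(r^{-s_0})$ cylinders with $\lambda_w\asymp r$. ∎

## 7. Counterexamples

In both examples $f$ is first defined as an orientation preserving embedding of finitely many disjoint boxes. By the disc theorem it extends to a diffeomorphism of the whole space.

### 7.1. Finite smoothness

*Proof of Theorem D.* For $x\in\{0,1,2\}^{\mathbb N_0}$ put $t(x)=\sum_{n\ge0}(2x_n+1)7^{-n-1}$. Let $L$ be a large integer and $\lambda=7^{-(r+1)L}$. Define
$$g(t(x))=x_0\sum_{m\ge1}\lambda^m\,\mathbf 1\{x_m=x_{m+1}=\dots=x_{Lm}=0\}.$$
The $m$-th term is constant on cylinders that are $7^{-Lm-1}$-separated. Using bump functions, extend it to $\mathbb R$ with $C^r$ norm $O(\lambda^m7^{rLm})$. Then $g$ is $C^r$ and $0\le g\le3\lambda$.

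For a small $\nu<\lambda$ and $a=0,1,2$, put
$$f(t,y,z)=\Big(7t-2a-1,\ \lambda y+g(t),\ \nu z+\frac{2a+1}7\Big)$$
on $[\frac{2a+1}7,\frac{2a+2}7]\times[-1,1]\times[0,1]$. The maximal invariant set is a dominated basic set. Its unstable slices have dimension $\log3/\log7$. The $y$-coordinate on $\Lambda_x$ is
$$Y_x(\omega)=\sum_{n\ge1}\lambda^{n-1}g\big(t(\omega_{-n}\dots\omega_{-1}x)\big).$$

Let $x=000\dots$, and let $\omega$ contain no zeros. Then $Y_x(\omega)$ is a constant multiple of $\sum_n\omega_{-n}\lambda^{2n}$. At such a point $p$,
$${\rm HD}(\Lambda^s(p))\ge\frac1{2\log(1/\lambda)}.$$

Now let $x=111\dots$. The first $n$ terms of the series are determined by the following data in the word $\omega_{-n}\dots\omega_{-1}$:

- the positions of the maximal runs of zeros of length at least $L$;
- for each such run, of length $\ell$, the $\lfloor\ell/(L-1)\rfloor$ letters preceding it.

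There are at most $3^{n/(L-1)}\sum_{i\le2n/L}\binom ni$ possibilities. This is at most $2^{n/4}$ if $L$ is large. Therefore
$$\overline{\rm BD}(\Lambda_x)\le\frac1{4\log(1/\lambda)}+\frac{\log3}{\log(1/\nu)}.$$
Take $q\in\Lambda_x$ and $\nu$ small enough. ∎

### 7.2. An affine horseshoe

*Proof of Theorem E.* We construct self-affine sets $A\subset\mathbb R^3$ and $B\subset\mathbb R^2$ with ${\rm HD}(A\times B)>{\rm HD}(A)+{\rm HD}(B)$. As in [DS], dimension is gained when the digit frequencies move around a circle. In $A$ alone the gain is hidden by a larger oscillation between scales. The factor $B$ cancels that oscillation.

Step 1. *Sets with several types of maps.* Let $\Omega$ be a finite set of types. For each coordinate $i$ and type $j$, let numbers $0<h_i(j)<\chi_i(j)$ be given. For large $N$, choose in the $i$-th coordinate $\lceil2^{Nh_i(j)}\rceil$ closed intervals in $(0,1)$ of length $2^{-N\chi_i(j)}$. Take all intervals of all types in that coordinate disjoint. The maps of type $j$ are all products of increasing affine maps from $[0,1]$ onto intervals of type $j$. Let $A$ be the attractor of all these maps.

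Regard a sequence $\xi$ of types as a step function on $[0,\infty)$. Define
$$F_\xi(T)=\sum_i\int_0^{t_i}h_i(\xi),\qquad\text{where }\int_0^{t_i}\chi_i(\xi)=T.$$

Choose types uniformly and independently, and then digits uniformly. A ball of radius $C2^{-NT}$ about a point with types $\xi$ contains all points with the same types up to $\max_i\lceil t_i\rceil$ and the same $i$-th digits up to $\lceil t_i\rceil$. So its measure is at least $2^{-NF_\xi(T)-O(T+N)}$. Hence
$${\rm HD}(A)\le\sup_\xi\liminf_{T\to\infty}F_\xi(T)/T+O(1/N).\tag{7.1}$$

Alternatively, fix $\xi$ and choose only the digits at random. A ball of radius $c_N2^{-NT}$ determines the $i$-th digits up to $\lfloor t_i\rfloor$. So its measure is at most $2^{-NF_\xi(T)+O(N)}$. For two such sets and any sequences $\xi,\xi'$, the product measure gives
$${\rm HD}(A\times B)\ge\liminf_{T\to\infty}\big(F^A_\xi(T)+F^B_{\xi'}(T)\big)/T.\tag{7.2}$$

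Step 2. *The data.* Let $\varepsilon$ be small, $r=\sqrt\varepsilon$ and $\kappa=1/20$. Put
$$\chi_i=e^{r_i}(1-\varepsilon b_i),\qquad h_i=c\chi_i+\kappa e^{r_i}a_i.$$
For $A$, the types are $(u,v)\in\{\pm1\}^2$ and $c=1/2$. With $w=v-u$, the three coordinates have
$$(r_i,a_i,b_i)=(0,u,v),\quad(3\varepsilon,-v,u),\quad(r,w,0).$$
For $B$, the types are $z\in\{\pm3\}$, and the two coordinates have
$$(r_i,a_i,b_i)=(0,z,0),\quad(r,-z,0).$$
For $B$ we take $c=c_B=3/4+O(r)$, chosen so that $\max_j\sum_ih_i(j)$ is the same for $A$ and $B$. For small $\varepsilon$ we have $0<h_i<\chi_i$, and the $\chi_i$ strictly increase with $i$.

The function $F$ also makes sense for paths with values in $[-1,1]^2$, respectively $[-3,3]$. Any such path can be approximated by a sequence of types with bounded error in the integrals. This changes $F$ by $O(1)$, so such paths are allowed in (7.2).

For a bounded path $a$ put $\bar a(\tau)=e^{-\tau}\int_0^{e^\tau}a$. This function is Lipschitz, since $a(e^\tau)=\bar a(\tau)+\bar a'(\tau)$. With $T=e^\tau$ and $t_i=e^{\tau_i}$, we have
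$$F^A(T)/T=\tfrac32+\kappa G_A(\tau),\qquad F^B(T)/T=2c_B+\kappa G_B(\tau),$$
where in each case
$$G(\tau)=\sum_i\frac{\bar a_i(\tau_i)}{1-\varepsilon\bar b_i(\tau_i)},\qquad\tau=\tau_i+r_i+\ln\big(1-\varepsilon\bar b_i(\tau_i)\big).\tag{7.3}$$

Step 3. *Upper bounds for the factors.* Let $\langle\cdot\rangle$ be the average over $\tau\in[0,S]$. We omit errors that tend to zero as $S\to\infty$. The function $G_B=\bar z(\tau)-\bar z(\tau-r)$ has mean zero. So $\liminf G_B\le0$ for every path.

For $A$, (7.3) gives
$$G_A=\bar w(\tau-r)-\bar w(\tau)+O(\varepsilon).\tag{7.4}$$
Changing the variable from $\tau$ to $\tau_i$, we find that the $i$-th term in (7.3) has mean $\langle\bar a_i+\varepsilon\bar a_i(\bar b_i-\bar b_i')\rangle+O(\varepsilon^2)$. Summing and integrating by parts,
$$\langle G_A\rangle=\varepsilon\langle\bar v\bar u'-\bar u\bar v'\rangle+O(\varepsilon^2)=2\varepsilon\langle\bar w\bar u'\rangle+O(\varepsilon^2).$$

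Suppose $\liminf G_A>0$. The difference in (7.4) has mean zero and is eventually at least $-O(\varepsilon)$. So its absolute value has mean $O(\varepsilon)$. The function $W(\tau)=\frac1r\int_{\tau-r}^\tau\bar w$ therefore satisfies $|W-\bar w|=O(r)$ and $\langle|W'|\rangle=O(\varepsilon/r)$. Hence
$$|\langle\bar w\bar u'\rangle|\le O(r)+|\langle W'\bar u\rangle|=O(\sqrt\varepsilon).$$
Thus $\liminf G_A\le O(\varepsilon^{3/2})$ for every path. By (7.1),
$${\rm HD}(A)+{\rm HD}(B)\le\tfrac32+2c_B+O(\varepsilon^{3/2})+O(1/N).\tag{7.5}$$

Step 4. *Lower bound for the product.* Take the path with $\bar u=\frac12\sin\tau$ and $\bar v=\frac12\cos\tau$. It stays in $[-1,1]^2$, and $\bar v\bar u'-\bar u\bar v'=\frac14$. Taylor expansion of (7.3) gives
$$G_A=\big[\bar u(\tau)-\bar v(\tau-3\varepsilon)+\bar w(\tau-r)\big]+\frac\varepsilon4+O(\varepsilon^2).$$
The bracket equals ${\rm Re}(\zeta e^{\mathrm i\tau})$ for some complex $\zeta$ with $|\zeta|\le r$. For $B$ take
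$$\bar z(\tau)=-{\rm Re}\,\frac{\zeta e^{\mathrm i\tau}}{1-e^{-\mathrm ir}}.$$
This path stays in $[-3,3]$, and $G_B$ cancels the bracket. By (7.2),
$${\rm HD}(A\times B)\ge\tfrac32+2c_B+\kappa\varepsilon/4-O(\varepsilon^2).$$
This exceeds the bound (7.5) if $\varepsilon$ is small and then $N$ is large.

Step 5. *The horseshoe.* By the choice of $c_B$, the numbers of maps defining $A$ and $B$ have a ratio bounded independently of $N$. Make them equal by adding boundedly many copies of the types to the smaller system and discarding some of the new maps. Both (7.1) and (7.2) remain true.

Let the maps be $\alpha_1,\dots,\alpha_n$ for $A$ and $\beta_1,\dots,\beta_n$ for $B$. Put
$$f=\beta_k^{-1}\times\alpha_k\quad\text{on }\beta_k([0,1]^2)\times[0,1]^3.$$
Then $\Lambda=B\times A$ is a basic set, and the five coordinate directions form a dominated splitting. Every stable slice has dimension ${\rm HD}(A)$, and every unstable slice has dimension ${\rm HD}(B)$. ∎

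## 8. Final remarks

**8.1. On the assumptions.** Infinitely many derivatives are needed only for Proposition 3.1. Roughness cannot be dropped from Theorem C. For example, the product of a self-similar Cantor set with a separated Bedford–McMullen carpet, having the same number of maps and unequal columns, is a dominated basic set with ${\rm HD}<{\rm BD}$.

**8.2. Remaining cases.** We do not settle the conjecture for three-dimensional basic sets without a dominated splitting of the two-dimensional bundle, or for $C^\infty$ diffeomorphisms in dimension four. Theorem E concerns Hausdorff dimension only.
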